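\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\DD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The restriction conjecture in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Fourier restriction estimates in the optimal open range for every smooth submanifold of $\RR^n$ whose curvature polynomial has the largest possible log canonical threshold. This covers all hypersurfaces of non-vanishing Gaussian curvature, all well-curved submanifolds of codimension two, and small pieces of generic submanifolds of any dimension $d\ge n/2$.
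\end{abstract}

\maketitle

\section{Introduction}

In the late 1960s, Stein discovered that curvature allows the Fourier transform of an $L^p$ function to be restricted to a submanifold $S\subseteq\RR^n$, and asked for which exponents this is possible. In dual form, given a smooth compactly supported measure $\mu$ on $S$, the question is when
\begin{equation}\label{ext}
\|\widehat{f\mu}\|_{L^p(\RR^n)}\lesssim\|f\|_{L^q(\mu)}.
\end{equation}
If $S$ has dimension $d$ and codimension $k\ge1$, the standard necessary conditions are $p>2n/d$ and $1/q+(n+k)/dp\le1$. Away from the boundary line, the expected answer for hypersurfaces is the following.

\begin{conjecture}[Stein]\label{stein}
If $k=1$ and $S$ has non-vanishing Gaussian curvature, then \eqref{ext} holds whenever both necessary conditions hold strictly.
\end{conjecture}

The planar case is due to Fefferman--Stein~\cite{Fef} and Zygmund~\cite{Zyg}. Recent manuscripts of OpenAI settle positively curved surfaces in $\RR^3$~\cite{OA1} and, through local smoothing, the sphere in all dimensions~\cite{OA2}. The latter also settles the Kakeya conjecture. For curvatures of mixed signs, Guo--Liu--Xi~\cite{GLX} reach $p>22/7$ in $\RR^3$, the hyperbolic paraboloid in $\RR^3$ is treated in~\cite{Hyp}, and Hickman--Iliopoulou~\cite{HI} obtain partial ranges in higher dimensions.

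In higher codimension the Gaussian curvature is replaced by the \emph{curvature polynomial}
\[F(\tau)=\det\langle\mathrm{II},\tau\rangle,\]
a form of degree $d$ on the normal space. Christ~\cite{Chr} and Mockenhaupt~\cite{Moc} studied the submanifolds for which $|F|^{-\kappa}$ is integrable on the real unit sphere for all $\kappa<k/d$, now called \emph{well-curved}. Estimates beyond the $L^2$ theory were obtained by Bak--Lee--Lee~\cite{BLL}, Guo--Oh~\cite{GO} and Gan--Guth--Oh~\cite{GGO}, among others. To our knowledge, the exponent $2n/d$ has been reached only in special cases, such as products, or when it is an even integer.

We prove that this integrability condition, imposed over $\CC$, gives the whole open range.

\begin{theorem}\label{main}
Let $S\subseteq\RR^n$ be a smooth submanifold of dimension $d$ and codimension $k$. Suppose that at every point of $S$
\begin{equation}\label{lc}
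\int_{\tau\in\CC^k,\ |\tau|\le1}|F(\tau)|^{-2\kappa}<\infty\qquad\text{for all }0<\kappa<k/d.
\end{equation}
Then \eqref{ext} holds whenever $p>2n/d$ and $1/q+(n+k)/dp<1$.
\end{theorem}

\begin{remark}
For $k=1$, condition \eqref{lc} says that the Gaussian curvature is non-zero, so we obtain conjecture~\ref{stein} in every dimension and signature. For $k=2$ it says that $F\ne0$ has no linear factor of multiplicity greater than $d/2$. This is equivalent to being well-curved, and it holds for complex hypersurfaces with non-degenerate second fundamental form.
\end{remark}

\begin{remark}
For any $k\le d$, condition \eqref{lc} holds for a generic second fundamental form. Indeed, the symmetric matrices of corank $c$ have codimension $c(c+1)/2$, and the determinant has multiplicity $c$ along them. Blowing up these strata shows that a generic linear section of the projective determinantal hypersurface is log canonical, and then its cone has threshold $k/d$. Condition \eqref{lc} cannot hold when $k>d$. We prove nothing in that case, nor on the line $1/q+(n+k)/dp=1$.
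\end{remark}

Our starting point is Arsovski's proof of the $p$-adic Kakeya conjecture~\cite{Ars}. He embeds $\ZZ/p^m\ZZ$ in the $p$-adic unit disc, takes a polynomial of low degree vanishing on the Kakeya set, and applies a Schwartz--Zippel lemma for valuations. We replace the disc by $\RR^3\supseteq\RR$, as suggested by the known analogy between the Fargues--Fontaine curve and the twistor line. The logarithm of the polynomial becomes a quaternionic plurisubharmonic function in the sense of Alesker~\cite{Ale}, which we handle by the methods of Bedford--Taylor~\cite{BT}. Two further ingredients are needed. Lemma~\ref{SZ} is a Schwartz--Zippel lemma for the normal planes of $S$, and is where \eqref{lc} enters. Lemma~\ref{hodge} passes from planes to oscillatory integrals by the Hodge--Riemann relations. For these we borrow Hitchin's twistor coordinate~\cite{Hit}, Verbitsky's quaternionic K\"ahler identities~\cite{Ver}, and the twisted differentials of Landau--Ginzburg theory~\cite{CV}. No earlier Kakeya or restriction estimate is used.

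\section{Proof}

We may assume that $k\ge2$: if $S$ is a hypersurface satisfying \eqref{lc}, then $S\times S$ satisfies \eqref{lc} and has the same range of exponents, and we can test on $f\otimes f$. After localizing and rescaling, $S$ is the graph of a smooth map $h$ from a neighborhood of the closed unit ball of $\RR^d$ to $\RR^k$. Put
\[\EE f(x)=\int e^{i(x'\cdot\xi+t\cdot h(\xi))}f(\xi)\,d\xi,\quad x=(x',t),\qquad F_\xi(\tau)=\det(\tau\cdot\nabla^2h(\xi)).\]
By Demailly--Koll\'ar~\cite[Theorem 0.2]{DK}, the integral in \eqref{lc} is continuous in $F$ when $\kappa$ is below the integrability threshold. Hence, uniformly in $|\xi|\le1$,
\begin{equation}\label{sub}
\vol\{\tau\in\CC^k:|\tau|\le1,\ |F_\xi(\tau)|\le\Delta\}\lesssim_\kappa\Delta^{2\kappa}\qquad(\kappa<k/d).
\end{equation}
Implied constants may depend on $n$, $h$ and $\eps$. We deduce theorem~\ref{main} from a discrete estimate.

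\begin{theorem}\label{local}
If $f$ is supported in $|\xi|\le1/2$ and $E\subseteq\ZZ^n$ lies in a ball of radius $R\ge1$, then for every $\eps>0$
\[\sum_{x\in E}|\EE f(x)|^2\lesssim R^\eps|E|^{k/n}\|f\|_{2n/d}^2.\]
\end{theorem}

\begin{proof}[Proof that theorem~\ref{local} implies theorem~\ref{main}]
This is Tao's $\eps$-removal argument~\cite{Tao}. Let $p_0=2n/d$, and let $f$ be supported in $|\xi|\le1/4$ with $\|f\|_{p_0}=1$. Call $M$ balls $B(x_i,R)$, $R\ge2$, \emph{sparse} if their centers are $(MR)^C$-separated, with $C$ large. Let $e_i=e^{ix_i\cdot(\xi,h(\xi))}$ and $\Pi_if=\bar e_i\cdot((e_i\chi f)*\psi)$, where $\chi$ is a cutoff equal to $1$ on $|\xi|\le1/4$ and $\psi$ is a mollifier at scale $(MR)^{-n-1}$. Then $\EE\Pi_if=\EE f+O((MR)^{-n})$ on $B(x_i,R)$.

No real $\tau\ne0$ has $\tau\cdot\nabla^2h(\xi)=0$, since otherwise $F_\xi$ would depend on $k-1$ variables and violate \eqref{lc}. So van der Corput's lemma gives $\|\Pi_i\Pi_j^*\|_{2\to2}\lesssim1/M$ for $i\ne j$. Interpolating with $L^\infty$ yields $\sum\|\Pi_if\|_{p_0}^{p_0}\lesssim1$. By H\"older's inequality, theorem~\ref{local} therefore holds for sets $E$ contained in a sparse union of $R$-balls.

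By \cite[Lemma 3.3]{Tao}, for every $J$ any finite $E\subseteq\ZZ^n$ is covered by $O(J|E|^{1/J})$ sparse families of radii $O(|E|^{C_J})$. Thus $\sum_E|\EE f|^2\lesssim|E|^{k/n+\eps}$ for all $E$ and $\eps$. Taking for $E$ the level sets of $\EE f$ gives $\|\EE f\|_{\ell^p(\ZZ^n)}\lesssim1$ for $p>p_0$. The same holds on translates of $\ZZ^n$, so $\EE$ maps $L^{p_0}$ to $L^p$. Now interpolate with the $L^1\to L^\infty$ bound.
\end{proof}

Let $X_n=\RR^n\times\CC^n$, with points $z=(x,y)$. We identify it with $\RR^n\otimes\RR^3$, with norm $|z|^2=|x|^2+4|y|^2$, and we identify $\RR^n$ with $\{y=0\}$. A \emph{form} is a function with values in the exterior algebra on the $dy_j$ and $d\bar y_j$; there are no $dx_j$. Let $\sigma$ be the antilinear algebra automorphism with $\sigma dy_j=d\bar y_j$ and $\sigma d\bar y_j=-dy_j$. Put
\[d_1=\partial+i\sum d\bar y_j\wedge\partial_{x_j},\qquad d_2=\bar\partial+i\sum dy_j\wedge\partial_{x_j},\qquad H=d_1d_2.\]
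The $d_j$ are anticommuting derivations of square zero, with $\sigma d_1=d_2\sigma$ and $\sigma d_2=-d_1\sigma$. For a one-form $a$ write $[a]=a\wedge\sigma a$. A form of top degree is identified with its coefficient relative to $\prod[dy_j]$ and is integrated against Lebesgue measure. Stokes' formula holds for $d_1$ and $d_2$, since they have constant coefficients.

\begin{definition}
A two-form is non-negative if it is a sum of forms $[a]$. A smooth real function $\phi$ is psh if $H\phi\ge0$, and a continuous one is psh if its mollifications are.
\end{definition}

We use the following elementary facts. By the quaternionic spectral theorem, a $\sigma$-invariant two-form equals $\sum c_j[e_j]$ for some real $c_j$ and some orthonormal basis $(e_j,\sigma e_j)$. Top-degree products of non-negative forms are non-negative. We have $[ca+c'\sigma a]=(|c|^2+|c'|^2)[a]$ and $[a+b]\le2[a]+2[b]$. By the chain rule, a convex increasing function of psh functions is psh. This applies to maxima, and to \emph{regularized maxima}, which are smooth and agree with the maximum when the arguments differ by more than a chosen width. Translations and real linear maps $X_m\to X_n$ pull psh functions back to psh functions. On $X_1=\RR^3$, psh means subharmonic, so psh functions are subharmonic in each variable $z_j\in\RR^3$.

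\begin{lemma}\label{comp}
Let $\phi,\phi'$ be psh and locally $C^{1,1}$ on an open set, in which $U=\{\phi<\phi'\}$ is relatively compact. Then $\int_U(H\phi')^n\le\int_U(H\phi)^n$.
\end{lemma}

\begin{proof}
The regularized maximum of $\phi$ and $\phi'-2\delta$, of width $\delta$, equals $\phi$ near $\partial U$. By Stokes' formula it has the same mass on $U$ as $\phi$. It equals $\phi'-2\delta$ on $\{\phi<\phi'-3\delta\}$. Let $\delta\to0$.
\end{proof}

The next lemma provides our substitute for a polynomial of degree $|E|^{1/n}$ vanishing on $E$.

\begin{lemma}\label{env}
Let $E\subseteq\ZZ^n\cap B(0,R)$ be non-empty and $1\le\rho\le R$. There is a smooth psh function $\phi_\rho$ on $X_n$, with derivatives of each order $O(1)$, that equals $-1$ within distance $\rho$ of $E$ and satisfies
\[\max(-1,-CR/|z|)\le\phi_\rho<0,\qquad\int(H\phi_\rho)^n\lesssim\rho^{3n}|E|.\]
It majorizes every psh $\phi\le0$ that is at most $-1$ within distance $\rho+2$ of $E$.
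\end{lemma}

\begin{proof}
Choose $-1\le g\le0$ with $\|g\|_{C^2}\lesssim1$, equal to $-1$ within distance $\rho+1$ of $E$ and to $0$ beyond distance $\rho+2$. Let $u$ be the supremum of the psh functions below $g$. One competitor is $\max(-1,-CR/|z_1|,\dots,-CR/|z_n|)$. If $v$ is a competitor, so is $v(\cdot+b)-C|b|$. Hence $u$ is Lipschitz, and it is psh by Dini's theorem. Then $\frac12(u(\cdot+b)+u(\cdot-b))-C|b|^2$ is a competitor, so $\nabla^2u\le C$. As $u$ is subharmonic, $|\nabla^2u|\lesssim1$ and $u<0$.

Suppose that $u$ is twice differentiable at $z_0$, with $u<g$ and $(Hu)^n>0$ there. Add $\delta(r^2/2-|z-z_0|^2)$ to its Taylor polynomial and take the maximum with $u$ on $B(z_0,r)$. For small $\delta$ and then small $r$ this is a competitor exceeding $u$, which is impossible. So $(Hu)^n$ is carried by the support of $g$, and has mass $O(\rho^{3n}|E|)$.

Let $\phi_\rho\ge u$ be a radial mollification of $u$ at unit scale. Lemma~\ref{comp} for $2u+\delta$ and $\phi_\rho$, with $\delta\to0$, bounds its mass by $2^n$ times that of $u$.
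\end{proof}

We now prepare for the Schwartz--Zippel lemma.

\begin{lemma}\label{prep}
Every finite set $\FF$ of non-zero polynomials on $\CC^k$ is contained in another such set $\GG$ with the following property. If no member of $\GG$ vanishes at $\tau$, then the path component $U$ of $\tau$ in $\{C^{-1}<|F/F(\tau)|<C\text{ for all }F\in\FF\}$ satisfies
\[\max_{G_1,\dots,G_k\in\GG}|\det(\nabla\log G_j(\tau))|\ge C^{-1}\vol(U)^{-1/2}.\]
Here $C$, $|\GG|$ and the degrees in $\GG$ are bounded in terms of $k$, $|\FF|$ and the degrees in $\FF$.
\end{lemma}

\begin{proof}
We induct on $k$, the case $k=0$ being trivial. After a unitary change of variables, each $F$ is a constant times a monic polynomial in $\tau_k$. Let $P$ be the squarefree part of $\tau_k\prod F$, with roots $r_i(\tau_1,\dots,\tau_{k-1})$. Apply the induction hypothesis to the non-zero coefficients of $\prod_{i\ne j}(Z-(r_i-r_j))$, obtaining $\GG'$ and $U'$. The roots $r_i$ are distinct on $U'$. At a zero of a polynomial, two of its terms are comparable. So on $U'$ each $|r_i-r_j|$ is comparable to one of boundedly many fixed numbers, and it changes by a bounded factor along any path.

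Let $r_1$ be the root nearest to $\tau_k$, at distance $\delta$. Choose $1\lesssim c\le1/2$ such that no $|r_1-r_j|$ is within a large constant factor of $c\delta$. Move $\tau_k$ straight towards $r_1$, into the annulus $c\delta<|\tau_k-r_1|<2c\delta$, and then carry this annulus along paths in $U'$. All the distances $|\tau_k-r_j|$ change by bounded factors, so $\vol(U)\gtrsim\delta^2\vol(U')$.

Since $P$ vanishes at $r_1$, Taylor's formula gives $|\partial_k\log\partial_k^jP(\tau)|\gtrsim1/\delta$ for some $j$. So we may take $\GG$ to consist of $\FF$, $\GG'$ and the non-zero $\partial_k^jP$.
\end{proof}

For $z=(x,y)$ and $\zeta\in\CC$ put $z(\zeta)=\bar y+i\zeta x+\zeta^2y$. Then
\begin{equation}\label{tw}
(d_1+\zeta d_2)z(\zeta)=0,\qquad d_2z(\zeta)=d\bar y-\zeta\,dy,\qquad\overline{z(\zeta)}=\bar\zeta^2z(-1/\bar\zeta).
\end{equation}
Thus any polynomial in $z(\zeta)$ is killed by $d_1+\zeta d_2$, and hence by $H$. We write points of $X_k$ as $T=(t,s)$. For a polynomial $G$ on $\CC^k$, let $\|G\|_T$ be the $L^2$ mean of $G(T(\zeta))$ over $|\zeta|=1$.

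\begin{lemma}\label{cap}
There is $C=C(n)$ such that the following holds. Let $A\ge2$, $\lambda\ge1$ and $V\ge A^{-2k}$. Let $F\ne0$ be a polynomial of degree $d$ on $\CC^k$ with $\vol\{|\tau|\le C,\ |F|\le C\Delta\}\le V^2$. If $\phi\le0$ is smooth and psh on $X_k$ with $|\nabla^2\phi|\lesssim A$, then
\[\int_{|T|\le1,\ \|F\|_T\le\Delta,\ \phi\ge-\lambda}(H\phi)^k\lesssim\lambda^kV(\log A)^C.\]
\end{lemma}

\begin{proof}
Apply lemma~\ref{prep} to $\{F,\tau_1,\dots,\tau_k\}$, and scale the members of $\GG$ to have coefficient norm $1$. Since $\|G\|_T\ge|G(\bar s)|$, the set of bounded $T$ where some $\|G\|_T<A^{-C'}$ has measure $O(A^{-cC'})$. We discard it, with $C'$ large. The rest splits into $(\log A)^{O(1)}$ \emph{classes}, on each of which $\delta_G/2<\|G\|_T\le\delta_G$ for all $G$. To a class attach $u=\sum_G\|G\|_T^2/\delta_G^2$. With $l_G(\zeta)=\nabla G(T(\zeta))/\delta_G$, we get from \eqref{tw}
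\[Hu=2\sum_G\oint[l_G(\zeta)\cdot(d\bar s-\zeta\,ds)],\]
where $\oint$ is the mean over $|\zeta|=1$. We claim that, for a class on which $|T|\lesssim1$ and $\|F\|_T\lesssim\Delta$,
\begin{equation}\label{class}
\int_{\text{class}}(Hu)^k\lesssim V.
\end{equation}

Consider the Hermitian forms $g_\zeta(v)=\sum_G|l_G(\zeta)\cdot v|^2+|\overline{l_G(-\zeta)}\cdot v|^2$ on $\CC^k$. Let $\mathsf T_j$ be the determinant of the form $\oint g_\zeta(P(\zeta))$ on $\CC^k$-valued polynomials $P$ of degree at most $j$. By the spectral theorem, $(\sum[a_i])^k/k!$ is the square root of the determinant of $\sum a_ia_i^*+(\sigma a_i)(\sigma a_i)^*$. Hence $(Hu)^k\approx\mathsf T_1^{1/2}$. By the last identity in \eqref{tw}, $\mathsf T_2^{1/2}$ is comparable to the $3k$-dimensional Jacobian of the map $T\mapsto(G(T(\cdot))/\delta_G)_G$. This polynomial map has bounded degree and is bounded on the class. So B\'ezout's theorem, applied to its coordinate projections, gives $\int_{\text{class}}\mathsf T_2^{1/2}\lesssim1$.

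Next we use Szeg\H o's inequality. By the Schur complement formula, $\mathsf T_2/\mathsf T_1=\det\oint P^*g_\zeta P$ for some monic quadratic matrix polynomial $P$. Concavity of $\log\det$ and $\oint\log|\det P|\ge0$ give
\[\log(\mathsf T_2/\mathsf T_1)\ge\oint\log\det g_\zeta.\]
At some point of the circle, $|G(T(\zeta))|\approx\delta_G$ for all $G$. There lemma~\ref{prep} gives $|\det(l_{G_j})|\gtrsim1/V$ for some $G_1,\dots,G_k$. This determinant is a polynomial in $\zeta$ of bounded degree, so its geometric mean is $\gtrsim1/V$ as well. Hence $\mathsf T_1\lesssim V^2\mathsf T_2$, which proves \eqref{class}.

Now fix a class meeting the domain of integration. Apply lemma~\ref{comp} to $3\lambda(u/|\GG|-2)$ and a regularized maximum of $\phi$ and $-2\lambda$. The contribution of the class is then at most a constant times $\lambda^k\int_{u<2|\GG|}(Hu)^k$. On $\{u<2|\GG|\}$ we have $|T|\lesssim1$, $\|F\|_T\lesssim\Delta$ and $|Hu|\le A^{O(1)}$. Discard a negligible subset as before, with a larger $C'$, and split the rest into classes. Their functions $u'$ satisfy $Hu\lesssim Hu'$, so \eqref{class} finishes the proof.
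\end{proof}

\begin{lemma}\label{roots}
Let $\DD$ be a homogeneous polynomial of bounded degree on $\CC^n$. On the open subset of $X_n$ where $\DD(z(\zeta))$ has distinct roots $\zeta_i\in\mathbb P^1$, put $Y_{ij}=1-\log\operatorname{dist}(\zeta_i,\zeta_j)$, for the chordal distance of diameter $1$. If $C$ is large, then the smooth function
\[v=C\Big(\log|\DD(y)|+\tfrac12\sum_i\log(1+|\zeta_i|^2)\Big)-\sum_{i\ne j}\log Y_{ij}\]
is psh, and $Hv\gtrsim Y_{ij}^{-2}[d_2\log(\zeta_i-\zeta_j)]$ whenever $|\zeta_i|,|\zeta_j|\le2$.
\end{lemma}

\begin{proof}
By continuity we may assume that all roots are finite. Put $a_i=d_2\zeta_i$. By \eqref{tw}, $d_1\zeta_i=-\zeta_ia_i$, and so $H\zeta_i=0$. For $N_i=\log(1+|\zeta_i|^2)$ the chain rule gives
\[HN_i=[a_i]/(1+|\zeta_i|^2),\qquad[d_1N_i]\le HN_i.\]
Also $H\log|\DD(y)|=0$. Consider a pair $i\ne j$. The symmetry $(\zeta,d_1,d_2)\mapsto(-1/\zeta,d_2,-d_1)$ preserves $Y_{ij}$ and the forms $HN_i$, so we may assume that $|\zeta_j|\le2$. Let $g=\log(\zeta_i-\zeta_j)$ and $b=d_2g$. Then
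\[d_1g=-\zeta_ib-a_j,\qquad Hg=a_j\wedge b,\qquad 2d_1\operatorname{Re}g=-\zeta_ib-\sigma b-a_j.\]
Write $Y=Y_{ij}=1-\operatorname{Re}g+(N_i+N_j)/2$ and $\nu=HN_i+HN_j$. The last identity gives $[b]\lesssim[d_1Y]+\nu$. Expanding $[ra_j\pm r^{-1}\sigma b]\ge0$ gives $HY\le cY^{-1}[b]+O_c(Y)\nu$ for any $c>0$. Therefore
\[H(-\log Y)=Y^{-2}[d_1Y]-Y^{-1}HY\ge c'Y^{-2}[b]-O(1)\nu.\]
Sum over the pairs.
\end{proof}

The term in parentheses differs by $O(1)$ from the logarithm of the coefficient norm of $\DD(z(\cdot))$. So $v\to-\infty$ at the boundary of its domain, and its regularized maximum with a constant is smooth and psh on all of $X_n$.

Write $z=(z',T)\in X_d\times X_k$, with $z'=(x',y')$. The normal plane of $S$ at $\xi$, tensored with $\RR^3$, is
\[\pi_\xi=\{(-T\cdot\nabla h(\xi),T):T\in X_k\}\cong X_k.\]
Let $\pi_\xi(r)$ be its part with $|T|\le r$. Restricting a $2k$-form to $\pi_\xi$ is the same as multiplying it by $\prod_j[dy''_j]$, where $dy''=dy'+ds\cdot\nabla h(\xi)$.

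\begin{lemma}[Archimedean Schwartz--Zippel]\label{SZ}
Let $A\ge2$ and $M\ge1$. Let $\phi$ be smooth and psh on $X_n$, with $-A/|z|\le\phi\le0$, $\|\phi\|_{C^3}\le A$ and $\int(H\phi)^n\le M$. Then $m(\xi)=\int_{\pi_\xi(1)}(H\phi)^k$ satisfies
\[\int_{|\xi|\le1}m(\xi)^{n/k}\,d\xi\lesssim A^\eps M.\]
\end{lemma}

\begin{proof}
At a cost of $A^{d\eps}$, restrict $\xi$ to a ball of radius $A^{-\eps}$. There $h$ is within $O(A^{-10n})$ in $C^2$ of a Taylor polynomial of some degree $N=N(\eps)\ge3$. We may replace $h$ by any real polynomial map of degree at most $N$ whose coefficients are within $A^{-10n}$ of that one. This changes $m$ by $O(1)$ and preserves \eqref{sub} for $\Delta\ge A^{-2d}$.

By lemma~\ref{cap} and \eqref{sub}, the parts of $\pi_\xi(1)$ where $\|F_\xi\|_T\lesssim A^{-2d}$ or $\phi\ge-1$ contribute $O(A^\eps)$ to $m$. Split the rest dyadically, and let $m_{\Delta,\lambda}$ be the contribution of $\Delta/2<\|F_\xi\|_T\le\Delta$ and $\lambda<-\phi\le2\lambda$. The same lemma gives $m_{\Delta,\lambda}\lesssim A^\eps\lambda^k\Delta^{k/d}$. Since $n/k=1+d/k$, it suffices to prove
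\begin{equation}\label{L1}
\int m_{\Delta,\lambda}\,d\xi\lesssim\frac{(\log A)^{3d}M}{\lambda^d\Delta}.
\end{equation}

\emph{The caustic.} The map $\Gamma(\tau,\xi)=(-\tau\cdot\nabla h(\xi),\tau)$ from $\CC^k\times\CC^d$ to $\CC^n$ has critical set $F_\xi(\tau)=0$. Call a critical point \emph{simple} if $\tau\cdot\nabla^2h$ has a one-dimensional kernel $\CC u$, with $(\tau\cdot\nabla^3h)(u,u,u)\ne0$ and $\nabla^2h(u,u)\ne0$. At such a point $\Gamma$ is a fold and $\nabla_\tau F_\xi\ne0$. As $k\ge2$ and the $3$-jet of $h$ is arbitrary, for generic $h$ the other critical points have codimension at least two. Let $\DD$ be the reduced equation, of coefficient norm $1$, of the closure of the image of the simple points. It is homogeneous. At the simple points outside a further set of codimension two, $\DD\circ\Gamma$ is a unit times $F_\xi^2$, and $\nabla\DD$ is a non-zero multiple of $(u,\nabla h\,u)$.

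The curves $T(\cdot)$ are Zariski dense among quadratic maps $\CC\to\CC^k$, and a generic curve avoids sets of codimension two. So for real $(h,T,\xi)$ outside a semialgebraic null set, the following holds. The matrix polynomial $Q(\zeta)=T(\zeta)\cdot\nabla^2h(\xi)$ has invertible leading coefficient $Q_2$, its determinant has $2d$ simple roots $\zeta_i$, and each $\zeta_i$ gives a critical point of the kind just described. By \eqref{tw} we can label the roots and unit null vectors $u_i$ so that, for $i\le d$,
\[|\zeta_i|\le1,\qquad\zeta_{i+d}=-1/\bar\zeta_i,\qquad u_{i+d}=\bar u_i.\]
The $2d\times2d$ matrix $\mathsf U$ with rows $(u_i,\zeta_iu_i)$ is invertible, since its rows are eigenvectors of the companion matrix of $Q$.

\emph{Normal coordinates.} It follows that $Z\mapsto(u_i\cdot Z(\zeta_i))_{i\le d}$ maps $X_d$ onto $\CC^d$, with kernel $(T\cdot\nabla^2h)\RR^d$. Let $Z(g)$ be its right inverse with values orthogonal to the kernel, and put
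\[\Psi(T,\xi,g)=(Z(g)-T\cdot\nabla h(\xi),T),\qquad a_i=u_i\cdot(d\bar y''-\zeta_i\,dy'').\]
We make all choices semialgebraically, so that they are smooth off a null set. To compute the Jacobian of $\Psi$ at $g=0$, complexify $X_d$ to the space of quadratic polynomials, and split it into $Q\CC^d$ and the linear polynomials. We have $\bar g_i=\bar\zeta_i^2u_{i+d}\cdot Z(\zeta_{i+d})$ and $\sigma a_i=-\bar\zeta_ia_{i+d}$. Hence, with products over $i\le d$,
\[\operatorname{Jac}\Psi\approx\frac{|\det Q_2|}{|\det\mathsf U|\prod|\zeta_i|^2},\qquad\prod[a_i]=|\det\mathsf U|\prod|\zeta_i|\prod[dy_i''].\]
Now $|\det Q_2|/\prod|\zeta_i|$ is the Mahler measure of $\det Q$. Therefore
\begin{equation}\label{jac}
\operatorname{Jac}\Psi\cdot\prod[a_i]\approx\|F_\xi\|_T\prod[dy_i'']\qquad\text{at }g=0.
\end{equation}
At $z=\Psi(T,\xi,0)$, each $\zeta_i$ is a double root of $\DD(z(\zeta))$. For nearby $z$ it splits into $\zeta_i',\zeta_i''$. The function $(\zeta_i'-\zeta_i'')^2$ is analytic in $z$, and its differential at this point is a non-zero multiple of that of $\DD(z(\zeta_i))$. So at $z=\Psi(T,\xi,g)$, with $\delta\le|g_i|\le2\delta$ for all $i$,
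\begin{equation}\label{split}
(\zeta_i'-\zeta_i'')^2=c_ig_i+O(\delta^2),\qquad d_2\log(\zeta_i'-\zeta_i'')=\frac{a_i+O(\delta)}{2g_i},\qquad c_i\ne0.
\end{equation}

\emph{Uniformity.} There is a semialgebraic function $K(h,T,\xi)$, finite almost everywhere, such that for $\delta<1/K$ it bounds the constants in \eqref{split}, the $|c_i|^{-1}$, $(\operatorname{Jac}\Psi)^{-1}$, and the first two derivatives of $\Psi$. On a bounded set, any semialgebraic function that is finite almost everywhere exceeds $r$ only on a set of measure $O(r^{-c})$. We apply this to $K$, and to the semialgebraic function of $(h,z)$ given by the largest of the reciprocals of the root separations and of the norm of $\DD(z(\cdot))$. The latter is finite almost everywhere because $\DD$ is reduced.

Choose constants $C_1\ll C_2\ll C_3\ll C_4$ and put $\delta=A^{-C_3}$. By Fubini's theorem, there is an admissible $h$ for which $K\le A^{C_2}$ outside a set of $(T,\xi)$ of measure $A^{-C_1}$, and for which the function $v$ of lemma~\ref{roots} exceeds $-C_4\log A$ at $\Psi(T,\xi,g)$ for all but a proportion $A^{-C_1}$ of the remaining $(T,\xi,g)$. Here we used that $\Psi$ has bounded multiplicity where its Jacobian is non-zero. Replace $v$ by its regularized maximum with $-2C_4\log A$. Then $|v|\lesssim\log A$ on $|z|\le5A$.

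At the remaining points, lemma~\ref{roots} and \eqref{split} give $Hv\gtrsim(\delta\log A)^{-2}\sum[a_i+O(K\delta)]$. The set of $g$ has volume $\approx\delta^{2d}$. Integrating and using \eqref{jac} and $\|\phi\|_{C^3}\le A$, we get
\[\Delta\int m_{\Delta,\lambda}\,d\xi\lesssim(\log A)^{2d}\int_{\phi<-\lambda/2}(H\phi)^k\wedge(Hv)^d+A^{-d}.\]
Let $\tilde v=v/(C\log A)-3/2$, with values in $[-2,-1]$ on $|z|\le5A$. In this ball, the set $\{\phi<\phi/2+\lambda\tilde v/8\}$ lies between $\{\phi<-\lambda/2\}$ and $\{\phi<-\lambda/4\}$. By lemma~\ref{comp}, the last integral is $O((\log A)^d\lambda^{-d}M)$. This proves \eqref{L1}.
\end{proof}

We turn to oscillatory integrals. Until the end of lemma~\ref{hodge} no curvature is needed. We assume instead that $h$ is real on $\RR^d$, and holomorphic and bounded on $\{|\operatorname{Im}w_j|<2\}$. Let $\Omega=\{w=\xi+i\eta\in\CC:|\eta|<1\}$. Our calculus extends to $Y=X_n\times\Omega^d$: adjoin generators $dw_j$ and $d\bar w_j=\sigma dw_j$, and let $\partial,\bar\partial$ act on $w$ too. Put
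\[W=y'\cdot w+s\cdot h(w),\qquad D_1=d_1+d\overline W\wedge,\qquad D_2=d_2+dW\wedge.\]
These operators anticommute, have square zero, and satisfy
\begin{equation}\label{leib}
\begin{aligned}
d_1(a\wedge\sigma b)&=D_1a\wedge\sigma b-(-1)^{\deg a}a\wedge\sigma D_2b,\\
d_2(a\wedge\sigma b)&=D_2a\wedge\sigma b+(-1)^{\deg a}a\wedge\sigma D_1b.
\end{aligned}
\end{equation}
Call a form \emph{closed} if both $D_j$ kill it.

Let $\omega$ be a strictly positive form $HP$ on $Y$. At each point, $\omega=\sum_{j\le n+d}[e_j]$. We declare $(e_j,\sigma e_j)$ orthonormal, and use the volume form $\vol=\omega^{n+d}/(n+d)!$. Let $L=\omega\wedge$ and let $\Lambda$ be its adjoint.

\begin{lemma}\label{kahler}
We have $D_1^*=[\Lambda,D_2]$ and $D_2^*=-[\Lambda,D_1]$. The operator $\Box=D_jD_j^*+D_j^*D_j$ is elliptic, is independent of $j$, and commutes with $D_1,D_2,\Lambda$. If $a$ has degree $2d$, then
\begin{equation}\label{HR}
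(-1)^d\omega^k\wedge a\wedge\sigma a=k!\,\big(|a|^2+O(|a||\Lambda a|)\big)\vol.
\end{equation}
\end{lemma}

\begin{proof}
The operators $L,\Lambda$ generate $\mathfrak{sl}_2$, with $[L,\Lambda]=\deg-(n+d)$. For $\mathsf w=e^Le^{-\Lambda}e^L$ and forms $a,b$ of degree $j$,
\[\langle a,b\rangle\vol=(-1)^{j(j-1)/2}a\wedge\sigma\mathsf wb.\]
Both facts are immediate for a single pair $(e,\sigma e)$, and pass to tensor products. If $\deg a=2d$ and $\Lambda a=0$, then $\mathsf wa=L^ka/k!$. This gives \eqref{HR}.

By \eqref{leib} and Stokes' formula, $D_1^*=\mathsf w^{-1}D_2\mathsf w$ and $D_2^*=-\mathsf w^{-1}D_1\mathsf w$. Each $D_j$ commutes with $L$ and has weight $1$, so it is the highest vector of a two-dimensional representation under the commutator action. Hence $\mathsf w^{-1}D_j\mathsf w=[\Lambda,D_j]$. The Jacobi identity now shows that the two Laplacians differ by $[\Lambda,D_1D_2+D_2D_1]=0$. Also $[L,D_1^*]=D_2$, so $\Box$ commutes with $L$, and hence with $\Lambda$. Finally, the symbol of $D_2$ at a non-zero covector is the wedge product with a non-zero one-form, so $\Box$ is elliptic.
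\end{proof}

\begin{lemma}\label{thom}
There is a Schwartz form $\Theta$ of degree $2d$ on $\CC^d\times\CC^d$, supported in $\{|w_j|\le1/2\}$, that is killed by $\bar\partial+d(y\cdot w)\wedge$ and $\partial+d(\overline{y\cdot w})\wedge$. If $\Theta_r$ is its pullback under $(y,w)\mapsto(ry,w/r)$, then $\int\Theta_r\wedge\sigma\Theta_{r'}$ is a non-zero constant independent of $r,r'>0$.
\end{lemma}

\begin{proof}
Taking products, we may assume that $d=1$. Denote the two operators by $D_2$ and $D_1$. For $r>0$ put
\[e_r=\exp(-r|y|^2-|w|^2/r),\qquad\theta_r=e_r\,(dw-r\,d\bar y)\wedge(dy-r^{-1}d\bar w).\]
Direct computation gives $D_j\theta_r=0$, $r\partial_r\theta_r=-D_1D_2e_r$, and $\theta_1\wedge\sigma\theta_1=-4e_1^2[dy][dw]$. So $\theta_1=-D_1D_2G$ on $\{w\ne0\}$, where $G=\int_0^1e_r\,dr/r$. Take $\Theta=\theta_1+D_1D_2(\chi G)$, where $\chi(w)$ vanishes near $0$ and equals $1$ for $|w|\ge1/2$. Each $\Theta_r-\theta_1$ is $D_1D_2$ of a Schwartz function, so the last claim follows from \eqref{leib}.
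\end{proof}

Write $h(w)-h(\nu)=\mathsf q(w,\nu)(w-\nu)$, where $\mathsf q$ is the mean of $\nabla h$ over the segment from $\nu$ to $w$. For $\nu\in\RR^d$ let $y_\nu=y'+s\cdot\mathsf q(w,\nu)$. Then
\begin{equation}\label{shear}
W-y'\cdot\nu-s\cdot h(\nu)=y_\nu\cdot(w-\nu).
\end{equation}
Consequently, for $f\in C_c^\infty(\RR^d)$ and $r\le1$, the following superposition of pullbacks is a closed $2d$-form on $Y$:
\[\alpha[f,r]=\int f(\nu)\,e^{i(x'\cdot\nu+t\cdot h(\nu))}\,\Theta_r(y_\nu,w-\nu)\,d\nu.\]
It is compactly supported in $w$ and rapidly decreasing in $z'$.

\begin{lemma}\label{hodge}
Let $R$ be large, $\rho=R^\eps$, and $E\subseteq\ZZ^n\cap B(0,R)$. Let $B\ge R$ be a fixed power of $R$, and let $A=B^{C_0}$ with $C_0=C_0(n)$ large. Let $\phi^\sharp,\phi^\flat$ be smooth psh functions on $X_n$ that agree on $|z|\ge A/2$, with
\[|\nabla^2\phi^\sharp|\le A^2,\qquad|\nabla^j\phi^\flat|\le BA^{-j-1}\quad(j=2,3),\]
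and with $\rho^{-3}H|y|^2\le H\phi^\sharp\le H|y|^2$ within distance $\rho$ of $E$. If $f$ is supported in the unit ball, $\|f\|_2\lesssim1$ and $|\nabla^jf|\lesssim_jB^{j+1}$, then
\[\sum_{x\in E}|\EE f(x)|^2\lesssim\rho^C(1+I),\qquad I=\int|f(\xi)|^2\int_{\pi_\xi(2A)}(H\phi^\flat)^k\,d\xi.\]
\end{lemma}

\begin{proof}
The exponents $C$ below depend only on $n$, and not on $C_0$. Let $\ell^4=A^{-3}B^{-k}$. Let $P(\eta)=\sum P_1(\eta_j)$, where $P_1''\ge4$, $P_1=2\eta^2$ for $|\eta|\le1/2$, and $P_1''=(1-|\eta|)^{-2}$ near $\pm1$. We work on $\{|T|<10A\}\subseteq Y$, with
\[\omega_0=H(\ell^4|y|^2+P),\qquad\omega=\omega_0+H\phi^\sharp.\]
Norms refer to $\omega$ unless stated otherwise. The two metrics are comparable within a factor $A^C$ everywhere, and within $B^C$ where $|T|\ge A/2$. The fibers over $T$ are complete. So, by the usual cutoffs, Stokes' formula applies along them to integrable forms with integrable differentials.

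\emph{A spectral gap.} We claim that compactly supported forms of degree less than $2d$ satisfy
\begin{equation}\label{gap}
\|a\|^2\lesssim\begin{cases}A^C\langle\Box a,a\rangle&\text{always},\\ B^C\ell^2\langle\Box a,a\rangle&\text{if $a$ is supported in $|T|\ge A/2$.}\end{cases}
\end{equation}
Take the Fourier transform in $x'$, and at frequency $\nu$ use $y_\nu$ as a coordinate in place of $y'$. Since $A\le\ell^{-2}$, this distorts $\omega_0$ by a bounded factor. By \eqref{shear},
\[D_2=D'+\bar\partial_s+\sum ds_j\wedge(h_j(\nu)+i\partial_{t_j}),\qquad D'=\bar\partial+d(y_\nu\cdot(w-\nu))\wedge,\]
where $D'$ acts on $\CC^d\times\Omega^d$. For the metric $H(\ell^4|y_\nu|^2+P)$ on this space, and in degrees below $2d$,
\begin{equation}\label{model}
\|a\|\lesssim\ell(\|D'a\|+\|D'^*a\|).
\end{equation}
To see this, suppose first that $a$ is supported where all $|w_j-\nu_j|<1/2$, so that the metric is flat. After rescaling by $\ell$, the complex is a graded tensor product of $2d$ copies of $e\,\partial_{\bar u}+u\,e'$ on $L^2(\CC)\otimes\bigwedge(e,e')$. In degrees $0$ and $2$ each factor has Laplacian $-\partial_u\partial_{\bar u}+|u|^2\ge1$, and some factor must have degree $0$. This gives \eqref{model}. Suppose next that $a$ is supported in $|w_j-\nu_j|>1/4$. The contraction dual to $dy_{\nu,j}$, divided by $w_j-\nu_j$, has norm $O(\ell^2)$, and its anticommutator with $D'$ is $1$. This again gives \eqref{model}. A partition of unity in $w$ produces commutators of size $O(1)$, which are absorbed because $\ell$ is small.

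By \eqref{model} and completeness, the minimal solution operator $K$ of $D'$ has norm $O(\ell)$ and satisfies $D'K+KD'=1$ in degrees below $2d$. It acts at each $T$ separately and anticommutes with the remaining terms of $D_2$. Returning to the original coordinates, $a=D_2Ka+KD_2a$. Pairing with $a$ in the metric $\omega$ gives \eqref{gap}.

\emph{An explicit form.} Let $\alpha_0=\alpha[f,\ell]$, which is supported in $|\eta|\lesssim\ell$. Put $z''=(x'',y'')=z'+T\cdot\nabla h(\xi)$. Substitute $\nu=\xi-\ell u$ and use Taylor's formula. Since $A\ell^2+B^2\ell\lesssim A^{-1/2}$,
\begin{equation}\label{asym}
\alpha_0=\ell^de^{i(x'\cdot\xi+t\cdot h(\xi))}\Big(f(\xi)\int e^{-i\ell x''\cdot u}\,\Theta(\ell y'',u+i\eta/\ell)\,du+O(BA^{-1/2})\Big).
\end{equation}
Here forms are written in the generators $\ell\,dy''$, $\ell\,ds$, $dw/\ell$ and their conjugates, all of $\omega_0$-norm $\approx1/\ell$. By integration by parts in $u$, both terms decrease rapidly in $\ell z''$. In particular $\|\alpha_0\|_{\omega_0}\lesssim B^C$.

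Let $0\le\chi(T)\le1$ be a cutoff at scale $A$, equal to $1$ for $|T|\le A$ and to $0$ for $|T|\ge2A$. Then $|H\chi|\lesssim A^{-2}\ell^{-4}$, and $A^{-2}\ell^{-2}\le B^CA^{-1/2}$. We claim that
\begin{equation}\label{flux}
\Big|\int\chi\,\omega^k\wedge\alpha_0\wedge\sigma\alpha_0\Big|\lesssim1+I.
\end{equation}
By \eqref{leib}, $d_1$ and $d_2$ kill $\alpha_0\wedge\sigma\alpha_0$. So replacing $\phi^\sharp$ by $\phi^\flat$ in $\omega$ does not change the integral. In the terms containing $HP$, move $H$ onto $\chi$. As $P\lesssim\ell^2$ on the support, these terms are $O(B^CA^{-1/2})$. In the remaining term we insert \eqref{asym} and integrate in $\eta$. Up to another such error, the result is
\[\int|f(\xi)|^2\int_{X_d}\ell^{3d}\psi(\ell z'')\int_{\pi_\xi+(z'',0)}\chi\,(H\phi^\flat+\ell^4H|y|^2)^k\,dz''\,d\xi\]
for a fixed Schwartz function $\psi$. By the bounds on $\phi^\flat$, deleting $\ell^4H|y|^2$ and $z''$ changes the inner integral by $O(1+B^k|z''|/A)$. This proves \eqref{flux}.

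\emph{The harmonic representative.} By \eqref{gap} and the Riesz representation theorem, there is a form $\gamma$ of degree $2d-2$ with $\Box\gamma=\Lambda\alpha_0$ and $\|\gamma\|\lesssim A^C$. It is smooth by ellipticity. Put
\[\alpha=\alpha_0+D_1D_2\gamma.\]
As $\alpha_0$ is closed, lemma~\ref{kahler} gives $D_1D_2\Lambda\alpha_0=-D_1D_1^*\alpha_0=-\Box\alpha_0$. So $\Box\alpha=0$ and $\Box\Lambda\alpha=0$.

For any real cutoff $\psi$ we have the Caccioppoli identity
\[\|D_j(\psi a)\|^2+\|D_j^*(\psi a)\|^2=\operatorname{Re}\langle\Box a,\psi^2a\rangle+\big\||d_j\psi|\,a\big\|^2.\]
By completeness of the fibers, the resulting estimates extend to cutoffs $\psi(T)$ at scale $A$. These satisfy $B^C\ell|d_j\psi|\lesssim A^{-1/5}$. Together with \eqref{gap}, this shows that for nested shells $U\Subset U'$ in $A/2<|T|<10A$, separated by $\gtrsim A$, and for $a$ of degree below $2d$,
\[\|a\|_U\lesssim B^C\ell^2\|\Box a\|_{U'}+A^{-1/5}\|a\|_{U'}.\]
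Iterating boundedly many times gives $\|\gamma\|_U\lesssim B^C\ell^2$. Apply the identity to $\gamma$, and then to $D_2\gamma$, using $\Box D_2\gamma=D_2\Lambda\alpha_0$ and moving $D_2$ to the other side of the inner product. We get
\[\|D_j\gamma\|_U\lesssim B^C\ell,\qquad\|\alpha\|_U\lesssim B^C.\]
In the same way, $D_j\gamma$ and $\alpha$ have norm $O(A^C)$ on $|T|<9A$. Iterating for $\Lambda\alpha$ shows that its norm on $A<|T|<8A$ is $O(A^{-N})$ for every $N$. By the identity and the first case of \eqref{gap}, the same holds on $|T|<7A$.

By \eqref{leib},
\[\alpha\wedge\sigma\alpha-\alpha_0\wedge\sigma\alpha_0=H(\gamma\wedge\sigma\alpha+\alpha_0\wedge\sigma\gamma).\]
Multiply by $\chi\omega^k$, integrate, and move $H$ onto $\chi$. The right side contributes $O(A^{-2}\ell^{-4}\cdot B^C\ell^2)=O(1)$. So \eqref{HR} and \eqref{flux} give
\begin{equation}\label{energy}
\int_{|T|\le A}|\alpha|^2\vol\lesssim1+I.
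\end{equation}

\emph{Recovering $\EE f$.} For $x_0=(x_0',t_0)\in E$ let $\beta=\alpha[g,1]$, where $g(\nu)$ is $e^{-ix_0\cdot(\nu,h(\nu))}$ times a fixed cutoff equal to $1$ on the unit ball. Let $\psi(T)$ be a bump function of integral $1$ at unit scale around $(t_0,0)$. Consider
\[\int\psi\prod[ds_j]\wedge\alpha\wedge\sigma\beta.\]
By \eqref{leib}, we may replace $\alpha$ by $\alpha_0$ here. By Plancherel's theorem in $x'$ and lemma~\ref{thom}, the integral is then a non-zero constant times $\int f\bar g=\EE f(x_0)$.

On the other hand, $\psi\beta$ is supported in a fixed compact set of $w$ and decreases rapidly in $|z-x_0|$. For these $w$ and $|z-x_0|\le\rho$, the metric $\omega$ is within a factor $\rho^C$ of the standard one. Hence, for every $N$,
\[|\EE f(x_0)|^2\lesssim\rho^C\int_{|z-x_0|\le\rho}|\alpha|^2\vol+A^C\rho^{-N}.\]
Sum over $x_0$ and use \eqref{energy}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{local}]
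We may assume that $\eps$ is small, $R$ is large, $\emptyset\ne E\subseteq B(0,R)$ and $\|f\|_{2n/d}=1$. At a cost of $R^{O(\eps)}$, we may also assume that $f$ is supported in a ball $B(\xi_0,R^{-\eps})$. Mollifying $f$ at scale $R^{-n-1}$ changes $\EE f$ by $O(R^{-n})$ on $E$. Then $f$ is as in lemma~\ref{hodge}, with $B=R^{C(n)}$. Let $A$ and $\rho$ be as in that lemma. Let $\phi_\rho$ and $\phi=\phi_{2\rho}$ be given by lemma~\ref{env}. We build $\phi^\sharp$ and $\phi^\flat$ from these.

In $\RR^3$, a non-negative superharmonic function that is at least $1$ within distance $\approx1$ of a segment of length $r\ge2$ is $\gtrsim1/\log r$ within distance $O(r)$ of it. This follows by comparison with the potential of the segment. Applying it to one variable at a time gives, for any unit vector $e\in\RR^3$:
\begin{equation}\label{harn}
\begin{gathered}
\text{if $-\phi\ge\lambda$ on the unit neighborhood of $\{z+b\otimes e:b\in\RR^n,\ |b|\le r\}$,}\\
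\text{then $-\phi\gtrsim\lambda/(\log r)^n$ on $B(z,r)$.}
\end{gathered}
\end{equation}
Restricting $\phi$ to the spaces $z+b\otimes\RR^3$ with $z$ within distance $1$ of $E$, we see that $-\phi\gtrsim1/r$ within distance $1$ of $\RR^n\cap B(0,r)$, for $r\ge R$. So
\begin{equation}\label{low}
-\phi\gtrsim r^{-1}(\log r)^{-n}\quad\text{on }B(0,r).
\end{equation}

Put $A_0=A/R^4$ and $r=A_0/R$, and let $A_0\le|z|\le2A_0$. Choose $j$ with $|z_j|\gtrsim A_0$. For $|b|\le r$, the real linear map $1+b\,e_j^*/|z_j|$ sends $z$ to $z+b\otimes z_j/|z_j|$, and moves the points of $B(0,2R)$ by $O(1)$. The pullback of $\phi$ under this map followed by a translation of length at most $1$ is therefore at most $\phi_\rho$, by the last claim of lemma~\ref{env}. So \eqref{harn} applies with $\lambda=-\phi_\rho(z)$. Let $\psi_r$ be a radial mollifier at scale $r$, and put
\[\phi^\flat=C(\log R)^n\,\phi*\psi_r+1/A_0.\]
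With \eqref{low}, we conclude that $\phi^\flat\le\phi_\rho-1/A_0$ for $A_0\le|z|\le2A_0$, if $C$ is large. Since $\phi\ge-CR/|z|$, we also have $\phi^\flat\ge1/2A_0$ for $|z|\ge R^2A_0$, and $\phi^\flat$ obeys the derivative bounds of lemma~\ref{hodge}.

On $|z|\ge A_0$, let $\phi^\sharp$ be the regularized maximum of $\phi_\rho$ and $\phi^\flat$, of width $1/4A_0$. On $|z|\le A_0$, let it be the regularized maximum, of width $1/8$, of $\phi_\rho$ and
\[-\frac34+\frac{c}{\log R}\sum_j\log(\rho^2+|y_j|^2),\]
where $c$ is so small that this function takes values in $[-3/4,-1/2]$. Both definitions give $\phi_\rho$ near $|z|=A_0$. Within distance $\rho$ of $E$, $\phi^\sharp$ equals the displayed function. So $\phi^\sharp$ and $\phi^\flat$ satisfy the hypotheses of lemma~\ref{hodge}.

By Taylor's formula, $h$ is within $O(1/A)$ in $C^1$, on the support of $f$, of a real polynomial in the $\sin(\xi_j-\xi_{0,j})$ with degree and coefficients $O_\eps(1)$. Apply lemma~\ref{hodge} to this approximation. Passing back to $h$ changes both sides harmlessly, so
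\[\sum_{x\in E}|\EE f(x)|^2\lesssim\rho^C\Big(1+\int|f(\xi)|^2\int_{\pi_\xi(2A)}(H\phi^\flat)^k\,d\xi\Big).\]
Since $\phi\le\phi*\psi_r\le0$, the subset $\{2\phi+A^{-2}<\phi*\psi_r\}$ of $\pi_\xi$ contains $\pi_\xi(2A)$, by \eqref{low}, and is contained in $\pi_\xi(A^3)$. By lemma~\ref{comp}, the inner integral is at most $(\log R)^Cm(\xi)$, where $m(\xi)=\int_{\pi_\xi(A^3)}(H\phi)^k$.

Finally, the rescaling $\phi\mapsto A^3\phi(A^3\,\cdot)$ preserves the masses of $(H\phi)^n$ on $X_n$ and of $(H\phi)^k$ on $\pi_\xi$. So lemma~\ref{SZ}, with $A^{13}$ in place of $A$ and $M\lesssim\rho^{3n}|E|$, gives $\|m\|_{n/k}\lesssim R^{O(\eps)}|E|^{k/n}$. By H\"older's inequality,
\[\sum_{x\in E}|\EE f(x)|^2\lesssim R^{O(\eps)}\big(1+\|f\|_{2n/d}^2\|m\|_{n/k}\big)\lesssim R^{O(\eps)}|E|^{k/n}.\qedhere\]
\end{proof}

\begin{thebibliography}{GGO}
\bibitem[Ale]{Ale} S. Alesker, \emph{Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math. 127 (2003).
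\bibitem[Ars]{Ars} B. Arsovski, \emph{The $p$-adic Kakeya conjecture}, J. Amer. Math. Soc. 37 (2024).
\bibitem[BLL]{BLL} J.-G. Bak, J. Lee and S. Lee, \emph{Bilinear restriction estimates for surfaces of codimension bigger than 1}, Anal. PDE 10 (2017).
\bibitem[BT]{BT} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982).
\bibitem[CV]{CV} S. Cecotti and C. Vafa, \emph{Topological--anti-topological fusion}, Nuclear Phys. B 367 (1991).
\bibitem[Chr]{Chr} M. Christ, \emph{Restriction of the Fourier transform to submanifolds of low codimension}, thesis, University of Chicago, 1982.
\bibitem[DK]{DK} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).
\bibitem[Fef]{Fef} C. Fefferman, \emph{Inequalities for strongly singular convolution operators}, Acta Math. 124 (1970).
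\bibitem[GGO]{GGO} S. Gan, L. Guth and C. Oh, \emph{Restriction estimates for quadratic manifolds of arbitrary codimensions}, preprint, 2023.
\bibitem[GLX]{GLX} S. Guo, D. Liu and Y. Xi, \emph{Restriction estimates for surfaces with negative curvature in $\RR^3$}, arXiv:2606.16766.
\bibitem[GO]{GO} S. Guo and C. Oh, \emph{Fourier restriction estimates for surfaces of co-dimension two in $\RR^5$}, J. Anal. Math. 148 (2022).
\bibitem[HI]{HI} J. Hickman and M. Iliopoulou, \emph{Sharp $L^p$ estimates for oscillatory integral operators of arbitrary signature}, Math. Z. 301 (2022).
\bibitem[Hit]{Hit} N. Hitchin, \emph{Monopoles and geodesics}, Comm. Math. Phys. 83 (1982).
\bibitem[Hyp]{Hyp} \emph{Fourier restriction for the hyperbolic paraboloid in three dimensions}, arXiv:2612.41542.
\bibitem[Moc]{Moc} G. Mockenhaupt, \emph{Bounds in Lebesgue spaces of oscillatory integral operators}, Habilitationsschrift, Siegen, 1996.
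\bibitem[OA1]{OA1} OpenAI, \emph{Diagonal Fourier extension for positively curved surfaces in three dimensions}, preprint, September 2026, github.com/openai/math.
\bibitem[OA2]{OA2} OpenAI, \emph{Local smoothing for the Euclidean wave equation}, preprint, October 2026, github.com/openai/math.
\bibitem[Tao]{Tao} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. 96 (1999).
\bibitem[Ver]{Ver} M. Verbitsky, \emph{Hyperk\"ahler manifolds with torsion, supersymmetry and Hodge theory}, Asian J. Math. 6 (2002).
\bibitem[Zyg]{Zyg} A. Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. 50 (1974).
\end{thebibliography}

\end{document}
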